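\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline D}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Proper self-maps without pseudoconvexity]{Proper holomorphic self-maps of finite type domains without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\C^n$, $n\geq 2$, be a bounded domain, not necessarily pseudoconvex, with $C^\infty$ boundary of finite D'Angelo type. We prove that a proper holomorphic self-map of $D$ which is smooth up to the boundary is an automorphism. We deduce that every non-constant smooth CR self-map of a compact connected hypersurface of finite type in $\C^n$ is a diffeomorphism. The first statement extends a theorem of Huang and Pan on real-analytic boundaries. The proof rescales $D$ at a repelling periodic point on the boundary. Examples illustrate the role of the hypotheses.
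\end{abstract}

\maketitle

\section{Introduction}

Blaschke products have no counterpart in the ball of $\C^n$, $n\geq2$: by Alexander's theorem \cite{Al}, its proper holomorphic self-maps are automorphisms. It is a long-standing conjecture that the same holds for every bounded domain with smooth boundary (see \cite{Op,PSS}).

Most work on this problem concerns pseudoconvex domains. The conjecture was proved by Pinchuk for strongly pseudoconvex domains (see \cite{Pi,PSS}), and by Bedford and Bell \cite{BB} for pseudoconvex domains with real-analytic boundary. Coupet, Pan and Sukhov \cite{CPS1,CPS2} and Janardhanan \cite{Ja} treated pseudoconvex domains of finite type with circular symmetries. Opshtein \cite{Op} introduced the dynamics of the boundary map as a tool.

Much less is known without pseudoconvexity. Apart from results on domains with many symmetries, the closest theorem we know is due to Huang and Pan \cite{HP}: a proper self-map is an automorphism if the boundary is real-analytic and the map is smooth up to it. Analyticity confines the branch loci of all the iterates to finitely many varieties. For a $C^\infty$ boundary, even of finite type, infinitely many candidate varieties may accumulate at one point.

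Every compact real-analytic hypersurface of $\C^n$ is of finite type \cite{DF1}. We show that finite type alone suffices.

\begin{theorem}\label{main}
Let $D\subset\C^n$, $n\geq2$, be a bounded domain with $C^\infty$ boundary of finite D'Angelo type. Let $F:D\to D$ be a proper holomorphic map which extends smoothly to $\Db$. Then $F$ is an automorphism of $D$ and a diffeomorphism of $\Db$.
\end{theorem}

Nothing is assumed about the signature of the Levi form, which may vary along the boundary. In the special case of a pseudoconvex $D$ the smooth extension is automatic \cite{Ca,BC,DF3}.

The result has a version for hypersurfaces in which properness is not assumed.

\begin{theorem}\label{main-CR}
Let $M\subset\C^n$, $n\geq2$, be a compact connected $C^\infty$ real hypersurface of finite D'Angelo type. Then every $C^\infty$ CR map $f:M\to M$ is either constant or a diffeomorphism.
\end{theorem}

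The use of rescaling is suggested by the work of Bracci, Kosi\'nski and Zwonek \cite{BKZ}. They prove that a map between strongly pseudoconvex domains is injective by controlling it along curves that land at one boundary point, rescaling at that point, and using the rigidity of the limit model. In their setting the point is given and the model is the ball. Here both must be found. We show that the branch loci of the iterates of a branched map accumulate at a repelling periodic point of the boundary. Rescaling by the map itself then produces a polynomial model, of the kind described by Kim and Yoccoz \cite{KY}. This model has room for only finitely many branch varieties, which is a contradiction.

Three standard tools depend on pseudoconvexity: the Hopf lemma, lower bounds for the Kobayashi metric, and plurisubharmonic peak functions. Their places are taken by Proposition~\ref{Prop:hopf}, Lemma~\ref{Lem:thin} and Proposition~\ref{Prop:finite}.

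We do not prove the conjecture in full: finite type and boundary smoothness of $F$ remain hypotheses. Section~\ref{Sec:examples} shows that Theorem~\ref{main-CR} fails as soon as $M$ contains an analytic disc, and that both theorems fail outside the setting of compact boundaries in $\C^n$.

\section{Holomorphic maps near a boundary of finite type}

Throughout, $D$ is as in Theorem~\ref{main} and $M=\partial D$. We fix a smooth defining function $\rho$ with $|\nabla\rho|=1$ on $M$. On $\Db$, $|\rho|$ is comparable to the distance $\delta$ from $M$. We write $B^+(x,r)=\Db\cap B(x,r)$.

{\sl Finite type} means that for every $x\in M$ there is an integer $\Delta$ such that
\[
\ord(\rho\circ\gamma)\leq\Delta\,\ord(\gamma-x)
\]
for all non-constant holomorphic germs $\gamma:(\C,0)\to(\C^n,x)$. By truncation, $M$ contains no non-constant formal holomorphic curve.

Maps which are smooth on $\Db$ are extended smoothly across $M$. If such a map is holomorphic in $D$, its Taylor series at $x\in M$ has components in $\mathcal R_x=\C[[z-x]]$. Let $\mathfrak m$ be the maximal ideal of this ring. The {\sl colength} of an ideal $I$ is $\dim\mathcal R_x/I$. By Nakayama's lemma, it is at most $\mu$ if and only if $\dim\mathcal R_x/(I+\mathfrak m^{\mu+1})\leq\mu$, and then $\mathfrak m^\mu\subset I$. Hence the colength is upper semicontinuous when the coefficients of the generators vary continuously.

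We recall the essential type (see \cite{BR1}). Let $\rho(z,\zeta)$ be the Taylor series of $\rho$ at $x\in M$, with $\bar z$ replaced by $\zeta$. Let $\zeta_x(t)$, $t\in\C^{n-1}$, parametrize the smooth formal hypersurface $\{\rho(x,\zeta)=0\}$, and expand
\[
\rho(z,\zeta_x(t))=\sum_\alpha q^x_\alpha(z)\,t^\alpha .
\]
Let $I_x\subset\mathfrak m$ be the ideal generated by the $q_\alpha^x$, and let $\sigma(x)\geq1$ be its colength.

\begin{lemma}\label{Lem:sigma}
The function $\sigma$ is finite and upper semicontinuous on $M$.
\end{lemma}

\begin{proof}
Locally $\zeta_x$ can be chosen with coefficients continuous in $x$, which gives the semicontinuity. If $\sigma(x)=\infty$, then $I_x$ vanishes on a non-constant formal curve $\gamma$, so that $\rho(\gamma(s),\zeta_x(t))\equiv0$. Putting $t=0$ and conjugating, we see that $\bar\gamma$ lies in $\{\rho(x,\zeta)=0\}$. Hence $\rho(\gamma(s),\bar\gamma(s'))\equiv0$, which contradicts finite type.
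\end{proof}

Call a smooth map $F:\Db\to\Db$ {\sl admissible} if it is holomorphic in $D$, $F(M)\subset M$, and $u:=\det F'\not\equiv0$. The map of Theorem~\ref{main} and its iterates are admissible. For an admissible map we write
\[
\rho\circ F=\lambda\rho,
\]
with $\lambda$ smooth, and $\lambda\geq0$ on $\Db$. The idea that either the Hopf lemma holds or holomorphic functions extend is due to Baouendi and Rothschild \cite{BR2}. We prove the version we need.

\begin{lemma}\label{Lem:ext}
Let $F$ be admissible, and let $x\in M$ satisfy $\lambda(x)=0$. Then every holomorphic function on $D$ extends holomorphically to a neighbourhood of $y=F(x)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the inner unit normal at $y$, and let $U$ be a ball centred at $y$ on which $d\rho(\nu)<0$. Put $\D_r=\{s\in\C:|s-r|<r\}$. On $\overline{\D}_r$ we have $\re s\geq|s|^2/2r$, with equality on the circle. So if $\partial\rho_x(v)<0$ and $r$ is small, then $x+sv\in D$ for $s\in\overline\D_r\setminus\{0\}$.

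Choose such a $v$ with $u(x+sv)\not\equiv0$. Then choose a small $r$ for which this function has no zero on $\partial\D_r\setminus\{0\}$; only countably many $r$ are excluded. The disc $f(s)=F(x+sv)$ maps $\overline\D_r$ into $\Db\cap U$. It maps $\partial\D_r\setminus\{0\}$ into $D$, because $F$ is open where $u\neq0$. Since $\lambda(x)=0$,
\[
d\rho_y(f(s)-y)=O(|s|^2).
\]
Fix $t_1>0$ with $f(\overline\D_r)+[0,t_1]\nu\subset U$. Then $f(\overline\D_r)+t_1\nu\subset D$.

For $K\geq2/r$, $0<\eta<1$ and $0<s_0<1/K$, set $h(s)=-s-Ks^2$ and
\[
f_w(s)=w+f(s)-f(s_0)+\eta\,(h(s)-h(s_0))\,\nu .
\]
Let $s\in\partial\D_r$ with $|s|\leq1/K$. Then $\re h(s)\geq K|s|^2/2$ and $|h(s)|\leq2|s|$. The vector $b=f_y(s)-f(s)$ therefore satisfies
\[
|b|\leq C(s_0+\eta|s|),\qquad d\rho_y(b)\leq Cs_0^2-\eta s_0-\eta K|s|^2/2 .
\]
As $\rho(f(s))\leq0$ and $|f(s)-y|\leq C|s|$, Taylor's formula gives
\[
\rho(f_y(s))\leq-\eta s_0-\eta(K/2-C)|s|^2+Cs_0|s|+Cs_0^2,
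\]
with $C$ independent of $K,\eta,s_0$. Fix $K\geq 2C+2$. Since $Cs_0|s|\leq\eta|s|^2+C^2s_0^2/4\eta$, the right side is negative when $s_0/\eta^2$ is small. On the rest of the circle $f$ stays in a compact subset of $D$.

Thus, for suitable small $\eta$ and $s_0$, we have $f_w(\partial\D_r)\subset D$ for $w=y$, and hence for all $w$ in the segment $[y,y+t_1\nu]$. We also have $f_w(\overline\D_r)\subset D$ for $w=y+t_1\nu$. If $\varphi$ is holomorphic on $D$, then
\[
w\mapsto\frac1{2\pi i}\int_{\partial\D_r}\frac{\varphi(f_w(s))}{s-s_0}\,ds
\]
is holomorphic near the segment. It equals $\varphi(f_w(s_0))=\varphi(w)$ near $y+t_1\nu$, so it is the required extension.
\end{proof}

For $x\in M$, let $m(x)$ be the colength of the ideal of $\mathcal R_x$ generated by the components of $F-F(x)$. Note that $m(x)=1$ if and only if $u(x)\neq0$.

\begin{proposition}\label{Prop:hopf}
Let $F$ be admissible. Then:
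\begin{enumerate}
\item $\lambda>0$ on $M$, and $F:D\to D$ is proper, of some degree $d$;
\item $\sigma(x)\geq m(x)\,\sigma(F(x))$ for all $x\in M$;
\item $F:\Db\to\Db$ is open, and $\sum_{x\in F^{-1}(y)}m(x)=d$ for all $y\in M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x\in M$ and let $y=F(x)$. In terms of Taylor series,
\begin{equation}\label{eq:formal}
\rho(F(z),\bar F(\zeta))=\lambda(z,\zeta)\rho(z,\zeta).
\end{equation}

(1) Suppose that $\lambda(x)=0$. The set $F^{-1}(D)$ is dense in $D$, and $F:F^{-1}(D)\to D$ is proper, hence a finite branched covering. So each coordinate $z_j$ satisfies a monic equation $P_j(F(z),z_j)=0$, where the coefficients of $P_j(w,\cdot)$ are holomorphic functions of $w\in D$. By Lemma~\ref{Lem:ext} they extend across $y$. Therefore the non-zero polynomial $P_j(y,z_j)$ belongs to the ideal generated by $F-y$ in $\mathcal R_x$. It follows that $m(x)<\infty$, and so the Taylor series of $u$ at $x$ is not zero.

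We now argue as Ebenfelt and Son do in \cite{ES}. Let $\mathfrak p$ be a minimal prime over $(\lambda,\rho)$ in $\mathcal S=\C[[z-x,\zeta-\bar x]]$. It has height at most $2$. Differentiating \eqref{eq:formal} in $z$, we see that the entries of $\rho_z(F,\bar F)F'(z)$ lie in $\mathfrak p$. Some entry of $\rho_z(F,\bar F)$ is a unit, so $u(z)\in\mathfrak p$. Likewise $\bar u(\zeta)\in\mathfrak p$. Choose irreducible factors $a(z),b(\zeta)\in\mathfrak p$ of these two series.

The ring $\mathcal S/\mathfrak p$ has dimension at least $2n-2$, and $\mathcal R_x/(a)$ has dimension $n-1$. By Krull's theorem, $\mathcal S/(\mathfrak p+(z-x))$ has dimension at least $n-1$. It is a quotient of $\C[[\zeta-\bar x]]/(b(\zeta),\rho(x,\zeta))$, so $b$ equals $\rho(x,\zeta)$ up to a unit. In the same way $\rho(z,\bar x)\in\mathfrak p$. These two series generate a prime ideal of height $2$, which must be $\mathfrak p$. As $\rho(z,\zeta)\in\mathfrak p$, the formal complex hypersurface $\{\rho(z,\bar x)=0\}$ is contained in $M$. This contradicts finite type.

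Hence $\lambda>0$ on $M$, and $F^{-1}(M)\cap D$ is compact. If it contained a point $z$, the fibre through $z$ would be finite and $F$ would be open at $z$. This is impossible because $F(D)\subset\Db$. So $F$ is proper.

(2) Putting $z=x$ in \eqref{eq:formal} gives $\bar F\circ\zeta_x=\zeta_y\circ\psi$ for a formal map $\psi$ fixing $0$. Therefore
\[
\sum_\alpha q^x_\alpha(z)t^\alpha=\lambda(z,\zeta_x(t))^{-1}\sum_\beta q^y_\beta(F(z))\psi(t)^\beta ,
\]
and $I_x\subset(F^*I_y)\mathcal R_x$. In particular $m(x)<\infty$, so $\mathcal R_x$ is free of rank $m(x)$ over $F^*\mathcal R_y$. The colength of $(F^*I_y)\mathcal R_x$ is then $m(x)\sigma(y)$.

(3) Let $P$ be the Taylor polynomial of $F$ at $x$ of degree $m(x)$. By Nakayama's lemma, $P-y$ and $F-y$ generate the same ideal. This ideal contains $\mathfrak m^{m(x)}$, so $|P(z)-y|\geq c|z-x|^{m(x)}$ near $x$. Hence $x$ is isolated in $F^{-1}(y)$, and the local topological degree of $F$ at $x$ equals that of $P$, which is $m(x)$.

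Since $\lambda>0$ near $x$, the preimages near $x$ of a point of $D$ lie in $D$, where $F$ is holomorphic. So every point of $D$ close to $y$ has exactly $m(x)$ preimages near $x$, counted with multiplicity. Both assertions follow.
\end{proof}

\subsection{Analytic discs close to the boundary}

At a pseudoconcave point the Kobayashi metric stays bounded in some tangential direction. However, a disc which lies {\sl entirely} near $M$ must be small. The first half of the next proof is D'Angelo's argument \cite{DA} for the stability of finite type.

\begin{lemma}\label{Lem:thin}
There exist $C>0$ and $\epsilon\in(0,1)$ such that every holomorphic map $\varphi:\D\to\Db$ satisfies
\[
|\varphi'(0)|\leq C\bigl(\sup|\rho\circ\varphi|\bigr)^\epsilon .
\]
\end{lemma}

\begin{proof}
By compactness and the Cauchy estimates, we may assume that $\varphi(0)$ is close to a given $x_0\in M$ and that $t=\sup|\rho\circ\varphi|$ is small. Let $\Delta$ bound the type at $x_0$, and put $\mu=\Delta^n$, $l=2\mu$. For $x\in M$, let $p_x$ be the Taylor polynomial of degree $l$ of $\rho(x+\cdot)$. We claim that, in the space of real polynomials of degree at most $l$ vanishing at $0$, there is a closed ball $\mathcal K$ centred at $p_{x_0}$ such that
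\begin{equation}\label{eq:stable}
\ord(p\circ\gamma)\leq l\,\ord\gamma
\end{equation}
for all $p\in\mathcal K$ and all non-constant germs $\gamma:(\C,0)\to(\C^n,0)$.

Let $Z(z)=(z^\alpha)_{|\alpha|\leq l}$, and write $p=h_p(Z,Z)$ with $h_p$ a Hermitian form. Call a linear subspace $E\ni Z(0)$ {\sl $p$-isotropic} if $h_p$ vanishes on $E$. Let $I_E$ be the ideal generated by the polynomials $L\circ Z$, where $L$ runs over the linear forms vanishing on $E$.

If $E$ is $p_{x_0}$-isotropic, then $\ord(p_{x_0}\circ\gamma)\geq\ord\gamma^*I_E$. So $\ord\gamma^*I_E\leq\Delta\ord\gamma$ for all $\gamma$. An ideal with this property has colength at most $\Delta^n=\mu$ \cite{DA}. By semicontinuity and compactness of the Grassmannians, the same bound holds for every $p$ near $p_{x_0}$ and every $p$-isotropic $E$.

Suppose that $\ord(p\circ\gamma)>2\mu e$, where $e=\ord\gamma$. Then the Taylor coefficients of $Z\circ\gamma$ of order at most $\mu e$ span a $p$-isotropic space $E$, and $\ord\gamma^*I_E>\mu e$. This contradicts $\mathfrak m^\mu\subset I_E$, and proves the claim.

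Now consider the compact semialgebraic set of pairs $(p,\gamma)$, where $p\in\mathcal K$ and $\gamma$ is a polynomial curve of degree at most $l$, with $\gamma(0)=0$ and coefficients bounded by $\operatorname{diam}D$. By \eqref{eq:stable}, if the $l$-jet $j^l(p\circ\gamma)$ at $0$ vanishes, then $\gamma'(0)=0$. The {\L}ojasiewicz inequality \cite{BM} gives $\theta>0$ such that
\[
|\gamma'(0)|\leq C\|j^l(p\circ\gamma)\|^\theta .
\]
Take $x\in M$ nearest to $\varphi(0)$, $p=p_x$, and $\gamma=j^l\varphi-\varphi(0)$. The polynomial $j^l(p\circ\gamma)(s)$ is bounded by $C(t+|s|^{l+1})$ for $|s|\leq1/2$. Restricting to $|s|\leq t^{1/(l+1)}$, we see that its coefficients are $O(t^{1/(l+1)})$. This proves the lemma.
\end{proof}

We integrate this estimate along curves landing at the boundary, as in \cite{DF2}.

\begin{lemma}\label{Lem:HL}
There exist $C,r_*>0$ with the following property. Let $x\in M$ and $0<s<r\leq r_*$. Let $H:B^+(x,r)\to\Db$ be continuous, holomorphic in the interior, and such that $|\rho\circ H|\leq b|\rho|$. Then
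\[
|H(z)-H(x)|\leq C\,\frac r{r-s}\,(br)^\epsilon,\qquad z\in B^+(x,s).
\]
\end{lemma}

\begin{proof}
Let $t_0=(r-s)/2$. If $w\in D$ and $|w-x|\leq r-t_0$, then $H$ is defined on the ball of radius $\min(\delta(w),t_0)$ about $w$, and $|\rho\circ H|\leq Cb\,\delta(w)$ there. By Lemma~\ref{Lem:thin},
\begin{equation}\label{eq:der}
\|H'(w)\|\leq Cb^\epsilon\bigl(\delta(w)^{\epsilon-1}+r^\epsilon/t_0\bigr).
\end{equation}
Let $\nu$ be the inner unit normal at $x$. If $K$ is large and $r_*$ is small, depending only on $D$, the curve
\[
c(t)=x+t(z-x)+Kt(1-t)|z-x|^2\nu,\qquad t\in[0,1],
\]
lies in $B^+(x,s)$ and has length at most $2r$. Moreover $\delta(w+t\nu)\geq t/2$ for $w\in B^+(x,s)$ and $0\leq t\leq t_0$. Now integrate \eqref{eq:der} along the segment from $x$ to $x+t_0\nu$, the curve $c+t_0\nu$, and the segment from $z+t_0\nu$ to $z$.
\end{proof}

\subsection{Scaling at a contracting boundary point}

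Call $q\in M$ a {\sl contracting point} if there is a germ of smooth diffeomorphism $g$ fixing $q$, which preserves $D$ and $M$, is holomorphic on $D$, and is such that all eigenvalues of $g'(q)$ have modulus less than $1$.

The next lemma is essentially the theorem of Kim and Yoccoz \cite{KY}. We include a proof because we need the conjugacy to be holomorphic on $D$.

\begin{lemma}\label{Lem:model}
Let $q$ be a contracting point. There are a smooth diffeomorphism $\Phi$ from a neighbourhood of $q$ onto a neighbourhood of $0$, holomorphic on $D$, and a real polynomial $R$, such that $R\circ\Phi$ is a positive smooth multiple of $\rho$.
\end{lemma}

\begin{proof}
Assume $q=0$. By the Poincar\'e--Dulac theorem, there are a formal biholomorphism $T$ and a triangular polynomial automorphism $A$, both fixing $0$, with $T\circ g=A\circ T$ formally. The iterates $A^j$, $j\in\mathbb Z$, have bounded degree. As $j\to+\infty$, the coefficients of $A^j$ are $O(\theta^j)$ for some $\theta<1$, and those of $A^{-j}$ grow at most exponentially (see \cite[Appendix]{RR}).

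By Borel's lemma, we may regard $T$ as a smooth map. Then $T\circ g-A\circ T$ and $\bar\partial T$ are flat at $0$. Put $\Phi_j=A^{-j}\circ T\circ g^j$. On a small ball, $g^j\to0$ exponentially, while the derivatives of any fixed order of $g^j$ and $A^{-j}$ grow at most exponentially. By flatness, $\Phi_{j+1}-\Phi_j$ is $O(2^{-j})$ in every $C^l$ norm, and $\bar\partial\Phi_j\to0$ on $D$. The limit $\Phi$ is therefore smooth and holomorphic on $D$. It satisfies $\Phi'(0)=T'(0)$ and $\Phi\circ g=A\circ\Phi$.

Write $\rho\circ g=b\rho$ and $\kappa=b(0)>0$. All derivatives of $g^j=\Phi^{-1}\circ A^j\circ\Phi$ are $O(\theta^j)$. So $\beta=\prod_{j\geq0}(b\circ g^j)/\kappa$ is smooth and positive, and $R=(\beta\rho)\circ\Phi^{-1}$ satisfies $R\circ A=\kappa R$. Let $R_l$ be the Taylor polynomial of $R$ of degree $l$, where $\theta^{l+1}<\kappa$. Then $R=\lim\kappa^{-j}R_l\circ A^j$ is a limit of polynomials of bounded degree, hence a polynomial.
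\end{proof}

For an admissible map $G$, let $V_G=\{z\in D:\det G'(z)=0\}$ be its branch locus. The following is a local counterpart, without pseudoconvexity, of the finiteness used in \cite{BB}.

\begin{proposition}\label{Prop:finite}
Let $q$ be a contracting point. There are a neighbourhood $U$ of $q$ and finitely many sets $E_1,\dots,E_p\subset D$ with the following property. For every admissible $G$ and every $x\in\overline{V_G}\cap M\cap U$, there is an index $i$ such that $E_i\subset V_G$ and $x\in\overline{E_i}$.
\end{proposition}

\begin{proof}
We work near $0$ in the model of Lemma~\ref{Lem:model}, and put $\Omega=\{R<0\}$, $\Sigma=\{R=0\}$. For a real function $\varrho$, let
\[
\Lambda_\varrho=\det\begin{pmatrix}\varrho&\varrho_{\bar z_j}\\ \varrho_{z_i}&\varrho_{z_i\bar z_j}\end{pmatrix}
\]
be its Levi determinant. If $\Lambda_R$ vanished on an open subset of $\Sigma$, an open subset of $M$ would be foliated by complex manifolds \cite{Fr}. So it does not.

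We may assume that $\Sigma$ is given by $\bar z_n=\Theta(z,\bar z')$, with $\Theta$ holomorphic and $z'=(z_1,\dots,z_{n-1})$. On $\Sigma$ we have $\Lambda_R=\ell(z,\bar z')$, with $\ell(z,\zeta')\not\equiv0$ holomorphic. The tangential Cauchy--Riemann operators
\[
\bar L_j=\partial_{\bar z_j}+\Theta_{\zeta_j}(z,\bar z')\,\partial_{\bar z_n}
\]
act on functions of this form as $\partial_{\zeta_j}$.

Let $\mathcal I$ be the ideal of germs at $0$ generated by all the derivatives $\partial^\alpha_{\zeta'}\ell$. Choose $\alpha$ such that $h(z):=\partial_{\zeta'}^\alpha\ell(z,0)\not\equiv0$. We have
\[
h(z)=\sum_\beta\frac{(-\zeta')^\beta}{\beta!}\,\partial^{\alpha+\beta}_{\zeta'}\ell(z,\zeta'),
\]
so $h\in\mathcal I$ by Krull's intersection theorem. Thus there is a ball $B$ about $0$, on which $h$ is holomorphic and $\Phi^{-1}$ is defined, such that
\begin{equation}\label{eq:h}
h=\sum_\beta c_\beta\,\bar L^\beta\Lambda_R\qquad\text{on }\Sigma\cap B .
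\end{equation}
The sum is finite and the $c_\beta$ are real-analytic. Neither $h$ nor $B$ depends on $G$.

Let $G$ be admissible, $P=G\circ\Phi^{-1}$ and $v=\det P'$. By Proposition~\ref{Prop:hopf}, $\rho\circ P=\mu R$ with $\mu>0$ on $\Sigma$. Hence
\[
\mu^{n+1}\Lambda_R=|v|^2\,\Lambda_\rho\circ P\qquad\text{on }\Sigma\cap B .
\]
So $\Lambda_R$ is a smooth multiple of the CR function $v$. By \eqref{eq:h}, $h=vs$ on $\Sigma\cap B$ for a smooth function $s$. The zero set of $h$ is nowhere dense in $\Sigma$, so $s$ is CR.

We claim that, near each $x\in\Sigma\cap B$,
\begin{equation}\label{eq:incl}
\{v=0\}\cap\Omega\subset Y:=\{h=0\}.
\end{equation}
There is no complex hypersurface in $\Sigma$. By Tr\'epreau's theorem \cite{Tr}, all continuous CR functions on $\Sigma\cap B$ therefore extend holomorphically, near $x$, to one and the same side of $\Sigma$. If this side is $\Omega$, then $h=vs$ in $\Omega$ near $x$. Otherwise $v$ extends to both sides, and so it is holomorphic near $x$. The Taylor series of $s$ at $x$ is the restriction of a formal holomorphic series, so $v$ divides $h$ in $\C[[z-x]]$. It then divides $h$ in the ring of convergent series as well. In both cases \eqref{eq:incl} holds.

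Let $B'\Subset B$ be a ball about $0$. The set $Y_{\rm reg}\cap\Omega\cap B'$ is semianalytic and relatively compact in $B$, so it has finitely many connected components \cite{BM}. Let $x\in\Sigma\cap B'$ lie in the closure of $W=\{v=0\}\cap\Omega$. The set $W$ has pure dimension $n-1$. By \eqref{eq:incl}, near $x$ the set $W\cap Y_{\rm reg}$ is dense in $W$ and open in $Y_{\rm reg}$. Hence $x$ is in the closure of one of the components, on an open subset of which $v$ vanishes. Then $v$ vanishes on the whole component. We take for $U$ and the $E_i$ the preimages under $\Phi$ of $B'$ and of the components.
\end{proof}

\section{The proofs of Theorem~\ref{main} and Theorem~\ref{main-CR}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d$ be the degree of $F$, and put
\[
u_k=\det(F^k)'=\prod_{j<k}u\circ F^j,\qquad\lambda_k=\prod_{j<k}\lambda\circ F^j,\qquad V_k=V_{F^k}.
\]
In Steps 1--5 we assume that $V_1\neq\emptyset$, so that $d\geq2$, and we reach a contradiction.

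\smallskip
{\sl Step 1. Let $J$ be the closure of $\bigcup_k(\overline{V_k}\cap M)$. There is a non-empty compact set $X\subset J$ such that $F^{-1}(X)\subset X$ and $u\neq0$ on $F^{-1}(X)$.}
\smallskip

As $n\geq2$, the variety $V_1$ is not compact, so $J\neq\emptyset$. We have $F^{-1}(V_k)\subset V_{k+1}$ and $F^{-1}(M)=M$, and $F$ is open on $\Db$. Hence $F^{-1}(J)\subset J$.

Let $X$ be the set of points of $J$ where $\sigma|_J$ attains its maximum. It is non-empty and compact by Lemma~\ref{Lem:sigma}. If $F(x)\in X$, then $x\in J$, and Proposition~\ref{Prop:hopf}(2) forces $x\in X$ and $m(x)=1$. This proves the assertion. By Proposition~\ref{Prop:hopf}(3), each point of $X$ has exactly $d^k$ preimages under $F^k$.

\smallskip
{\sl Step 2. Along orbits in $X$, the normal derivative controls all directions.}
\smallskip

By compactness there are $r_0,L>0$ such that, for every $x\in F^{-1}(X)$, the map $F$ is injective on $B^+(x,r_0)$ and has an inverse branch $g_x:B^+(F(x),r_0)\to\Db$ with $g_x(F(x))=x$, and
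\[
|\rho(F(z))|\leq\lambda(x)e^{L|z-x|}|\rho(z)|,\qquad
|\rho(g_x(z))|\leq\lambda(x)^{-1}e^{L|z-F(x)|}|\rho(z)|
\]
on the respective domains.

By a {\sl chain} we mean points $x_0,\dots,x_k\in X$ and maps $h_j:B^+(x_{j-1},r_0)\to\Db$ with $h_j(x_{j-1})=x_j$, of one of two kinds:
\begin{itemize}
\item {\sl forward}: $h_j=F$ for all $j$; then we put $b_j=\lambda_j(x_0)$;
\item {\sl backward}: $F(x_j)=x_{j-1}$ and $h_j=g_{x_j}$ for all $j$; then we put $b_j=\lambda_j(x_j)^{-1}$.
\end{itemize}
Let $H_j=h_j\circ\dots\circ h_1$, $H_0=\mathrm{id}$ and $b_0=1$.

We claim that for every $\eta>0$ there are $c_\eta,C_\eta>0$ with the following property. If $r>0$ and $b_je^{2\eta j}r\leq c_\eta$ for $0\leq j\leq k$, then every $H_j$ is defined on $B^+(x_0,r/2)$, and there
\begin{equation}\label{eq:distortion}
|\rho\circ H_j|\leq b_je^{\eta j}|\rho|,\qquad|H_j-x_j|\leq C_\eta(b_je^{2\eta j}r)^\epsilon<r_0 .
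\end{equation}

Take $c_\eta\leq r_*$, and let $U_j=B^+(x_0,r/2+r/(j+2))$. Suppose that $H_j$ is defined on $U_j$ and satisfies the first inequality there. This is trivial for $j=0$. By Lemma~\ref{Lem:HL}, on $U_{j+1}$ we have
\[
|H_j-x_j|\leq C(j+3)^2(b_je^{\eta j}r)^\epsilon\leq C_\eta(b_je^{2\eta j}r)^\epsilon .
\]
Choose $c_\eta$ so that $C_\eta c_\eta^\epsilon<\min(r_0,\eta/L)$. Then, if $j<k$, the map $H_{j+1}$ is defined on $U_{j+1}$ and satisfies the first inequality there. The claim follows by induction.

\smallskip
{\sl Step 3. There is $\alpha>0$ such that $M_k:=\max\{\lambda_k(x):x\in F^{-k}(X)\}\geq e^{\alpha k}$ for all $k$.}
\smallskip

Since $F^{-1}(X)\subset X$, we have $M_{k+l}\leq M_kM_l$. So $\frac1k\log M_k$ converges to its infimum $\alpha$, and we must show that $\alpha>0$.

Suppose not, and let $\eta>0$. There is $C\geq1$ with $M_j\leq Ce^{\eta j}$ for all $j$. Fix $y\in X$. For each $x\in F^{-k}(y)$, apply \eqref{eq:distortion} to the forward chain from $x$ to $y$, with $r=c_\eta e^{-3\eta k}/C$. For $j<k$, the map $F^j$ sends $B^+(x,r/2)$ into $B^+(F^j(x),r_0)$, where $F$ is injective. Hence $F^k$ is injective on $B^+(x,r/2)$.

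The $d^k$ points of $F^{-k}(y)$ are thus at mutual distance at least $r/2$. Comparing volumes gives $d^k\leq C'e^{6n\eta k}$, with $C'$ independent of $k$. This is false if $6n\eta<\log d$.

\smallskip
{\sl Step 4. The set $X$ contains a periodic point $q$ of $F$ which is a contracting point.}
\smallskip

We use the selection of times due to Pliss \cite{Pl}. For large $k$, take $x\in F^{-k}(X)$ with $\lambda_k(x)\geq e^{\alpha k}$, and let $S_j=\log\lambda_j(x)-\alpha j/2$. Call $j\leq k$ a {\sl record} if $S_j\geq S_i$ for all $i\leq j$. We have $S_0=0$ and $S_k\geq\alpha k/2$, and the increments of $S_j$ are bounded independently of $k$. So the number of records tends to infinity with $k$. If $j$ is a record, the backward chain $x_l=F^{j-l}(x)$, $0\leq l\leq j$, satisfies $b_l\leq e^{-\alpha l/2}$.

Fix $\eta=\alpha/8$ and $r=c_\eta$, and cover $X$ by finitely many balls of radius $r/16$. By the pigeonhole principle, there are records $i<j$, with $N=j-i$ as large as we wish, such that $|F^i(x)-F^j(x)|<r/8$. Consider the backward chain from $x_0=F^j(x)$ to $x_N=F^i(x)$, and put $g=H_N$. If $N$ is large, \eqref{eq:distortion} gives
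\[
g:B^+(x_0,r/2)\to B^+(x_0,r/4),\qquad|\rho\circ g|\leq\kappa|\rho|,\qquad\kappa<1 .
\]
Thus $g$ can be iterated, and $|\rho\circ g^l|\leq\kappa^l|\rho|$. Put $\theta=\kappa^\epsilon$. By Lemma~\ref{Lem:HL},
\begin{equation}\label{eq:contract}
|g^l(z)-g^l(x_0)|\leq C\theta^l,\qquad z\in B^+(x_0,r/3).
\end{equation}
Taking $z=g(x_0)$, we see that $g^l(x_0)$ converges to a fixed point $q$ of $g$, with $|q-x_0|\leq r/4$. Since $F^N\circ g=\mathrm{id}$, all the points $g^l(x_0)$ lie in $X$. Hence $q\in X$ and $F^N(q)=q$.

It remains to check the eigenvalues of $g'(q)$. Write $\C^n=E_s\oplus E_u$, where the two summands correspond to the eigenvalues of modulus $<1$ and $\geq1$. Suppose that $E_u\neq0$. Choose $\theta'\in(\theta,1)$ larger than the spectral radius on $E_s$. Choose norms for which $g'(q)$ has norm less than $\theta'$ on $E_s$, and stretches $E_u$ by a factor greater than $\theta'$.

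Near $q$, the map $g-g'(q)$ has an arbitrarily small Lipschitz constant. So if two points near $q$ differ by a vector in the cone $\{\|w_u\|\geq\|w_s\|\}$, then so do their images, and $\|w_u\|$ is multiplied by at least $\theta'$. By \eqref{eq:contract}, the orbits of points of $D$ close to $q$ remain close to $q$. Taking two such points with $0\neq z-z'\in E_u$, we get $|g^l(z)-g^l(z')|\geq c\,\theta'^{\,l}$ for all $l$. This contradicts \eqref{eq:contract}.

\smallskip
{\sl Step 5. $F$ is unbranched.}
\smallskip

The orbit of the periodic point $q$ lies in $F^{-1}(X)$. By Step 1, $u_k(q)\neq0$ for all $k$.

On the other hand $q\in J$, so there are points $y_j\in\overline{V_{k_j}}\cap M$ converging to $q$. By Proposition~\ref{Prop:finite}, after passing to a subsequence, there is a single index $i$ with $y_j\in\overline{E_i}$ and $E_i\subset V_{k_j}$ for all $j$. Then $q\in\overline{E_i}\subset\overline{V_{k_1}}$, and so $u_{k_1}(q)=0$. This contradiction shows that $V_1=\emptyset$.

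\smallskip
{\sl Step 6. $F$ is injective.}
\smallskip

This step goes back to Pinchuk \cite{Pi}; we give the argument in our setting. By Step 5, $F$ is a covering, so it preserves the infinitesimal Kobayashi metric $k_D$. Choose $k_1<k_2<\dots$ such that $F^{k_j}$ converges locally uniformly to a map $G:D\to\Db$.

Suppose that $G(z_0)\in D$ for some $z_0$. From
\[
\frac{|v|}{\operatorname{diam}D}\leq k_D(z_0;v)=k_D\bigl(F^k(z_0);(F^k)'(z_0)v\bigr)\leq\frac{|(F^k)'(z_0)v|}{\delta(F^k(z_0))}
\]
we see that $G'(z_0)$ is invertible. A limit $H$ of a subsequence of $F^{k_{j+1}-k_j}$ satisfies $H\circ G=G$ near $z_0$, so $H=\mathrm{id}$. If $F(z)=F(z')$, then $H(z)=H(z')$, and hence $z=z'$.

Suppose instead that $G(D)\subset M$. By finite type, $G$ is a constant $y\in M$. Every loop in $D$ is then sent by some iterate into a small neighbourhood of $y$, so its image is null-homotopic in $D$. A covering is injective on fundamental groups. Hence $D$ is simply connected, and $F$ is injective.

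In both cases $d=1$. By Proposition~\ref{Prop:hopf}(3), $F$ is bijective on $\Db$ and $u\neq0$ on $M$. So $F$ is a diffeomorphism of $\Db$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-CR}]
Let $D$ be the bounded component of $\C^n\setminus M$. By the Hartogs--Bochner theorem, $f$ extends to a map $F:\Db\to\C^n$, smooth on $\Db$ and holomorphic in $D$.

Suppose first that $\det F'\equiv0$. Consider an open subset of $M$ on which $df$ has constant rank and $F'$ has constant complex rank $k<n$. If $\ker F'\subset TM$ there, the fibres of $f$ are complex submanifolds of $M$ of dimension $n-k>0$, which is impossible. So $\ker F'\not\subset TM$, and the image of $df$ is the complex subspace $F'(\C^n)$. Locally the image of $f$ is then a complex submanifold of $M$ of dimension $k$, whence $k=0$. Such open sets are dense in $M$, so $f$ is constant.

Suppose now that $\det F'\not\equiv0$, and let $W=\C^n\setminus\Db$. Since $F(M)\subset M$, the map $F:F^{-1}(W)\to W$ is proper. If $F^{-1}(W)$ were non-empty, this map would be onto the connected unbounded set $W$, whereas $F$ is bounded. Hence $F(\Db)\subset\Db$, and $F$ is admissible. By Proposition~\ref{Prop:hopf} it is a proper self-map of $D$, and Theorem~\ref{main} applies.
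\end{proof}

\section{Special cases: analytic discs and disc bundles}\label{Sec:examples}

We first note that the theorems apply to many domains which are neither pseudoconvex nor real-analytic.

\begin{example}
Let $D_0$ be a bounded non-pseudoconvex domain with real-analytic boundary. It is of finite type by \cite{DF1}. By \eqref{eq:stable} and compactness, every sufficiently $C^\infty$-small perturbation of $D_0$ is again of finite type, and it is not pseudoconvex. Theorem~\ref{main} applies to all these domains.
\end{example}

In Theorem~\ref{main-CR}, some condition excluding complex curves is necessary.

\begin{example}
Suppose that a compact connected hypersurface $M\subset\C^n$ contains a non-constant analytic disc $\varphi:\D\to M$. For small $c>0$, the map $z\mapsto\varphi(cz_1)$ is a smooth CR self-map of $M$. It is neither constant nor a diffeomorphism.
\end{example}

Finally, the boundary must be compact, and $\C^n$ cannot be replaced by an arbitrary complex manifold.

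\begin{example}
The unbounded domain $\{(z,w)\in\C^2:|w|^2<e^{-|z|^2}\}$ has strongly pseudoconvex real-analytic boundary. The map $(z,w)\mapsto(2z,w^4)$ is a proper self-map of it, of degree $4$ (see \cite{TW}).

There is a compact version, of a kind which goes back to Burns and Shnider \cite{BS}. Let $E$ be an elliptic curve, and give $L=\mathcal O_E(-[0])$ a Hermitian metric with translation invariant curvature. The pull-back of $L$ under multiplication by $2$ is isometrically isomorphic to $L^{\otimes4}$. So $v\mapsto v^{\otimes4}$ induces a proper self-map of degree $16$ of the unit disc bundle of $L$, whose boundary is compact and strongly pseudoconvex. The branch locus of every iterate is the zero section. It does not reach the boundary, so the set $J$ of Step~1 is empty.
\end{example}

\end{document}
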